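# Stable Equilibrium without Molecular Chaos: A Newtonian Approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether a Lévy velocity equilibrium follows from Newton's laws. A tracer of mass $M$ moves through an infinite one-dimensional ideal gas of particles of mass $m\ll M$. All recollisions are kept and no collision rate is postulated. For every even gas velocity density with finite variance, we bound the distance between the tracer velocity and the solution of a linear Langevin equation, averaged over an infinite time. This allows us to let $t\to\infty$ first and $\epsilon=m/M\to0$ afterwards. Suppose the gas speed exceeds $x$ with probability $\sim Ax^{-\alpha}$. The time-averaged tracer distribution is then Maxwellian for $\alpha\ge3$, and Lévy stable with index $\alpha-1$ for $2<\alpha<3$. For $1<\alpha<2$, where the constant-rate Boltzmann equation predicts a narrow Lévy equilibrium, the tracer instead spends a positive fraction of its time at speeds that diverge as $\epsilon\to0$. A generalized temperature and a fractional Fokker–Planck equation are derived from the mechanics.

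## I. Introduction

Maxwell's velocity distribution reflects the Gaussian central limit theorem, and one may ask whether Lévy's limit theorems have a similar mechanical counterpart. Barkai [1,2] studied this question for a heavy tracer in a gas whose velocities obey

$$\mathrm{Prob}(|v|>x)\sim Ax^{-\alpha},\qquad x\to\infty. \tag{1}$$

In the Rayleigh limit $\epsilon\to0$ he found a Lévy equilibrium of index $\alpha$ for $\alpha<2$, and a Maxwellian for gases with finite moments. His model assumes molecular chaos and a collision rate independent of the velocities. Removing the second assumption was left open in Ref. [1].

Velocity-dependent rates in non-Maxwellian baths have since been studied at the level of kinetic equations [3], and Langevin equations with Poisson noise have been derived from master equations [4]. These works retain molecular chaos.

Derivations from mechanics begin with Holley [5] and Dürr, Goldstein and Lebowitz [6]. They obtained the Gaussian Ornstein–Uhlenbeck process over a fixed number of relaxation times; see also Ref. [7]. Szász and Tóth [8] reached times of order $\epsilon^{-2+\delta}$ in a Maxwellian gas. For heavy tails, Matthies and Syntaka [9] derived a fractional diffusion equation for the position of a tracer of equal mass. They work in the Boltzmann–Grad limit, on time intervals on which recollisions are unlikely. None of these results gives the long-time velocity distribution in a non-Maxwellian gas, where no invariant Gibbs measure is available.

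Here we remove both assumptions of Ref. [1] and keep its order of limits, $t\to\infty$ before $\epsilon\to0$. Equilibrium is defined by time averages along a trajectory. For a fixed gas velocity density the results are as follows.

| Gas | Constant-rate model | Newtonian dynamics |
|---|---|---|
| $\alpha\ge3$ | Maxwell | Maxwell |
| $2<\alpha<3$ | Maxwell | Lévy, index $\alpha-1$ |
| $1<\alpha<2$ | Lévy, width $\epsilon^{1-1/\alpha}\to0$ | speeds of order at least $\epsilon^{1-2/\alpha}\to\infty$ for a positive fraction of time |

The main difficulty is that a power-law gas occasionally makes the tracer faster than a typical gas particle. The tracer then clears a cavity in which there is no friction, and it overtakes particles that it struck long before. Over an infinite time this happens infinitely often.

We control these events with two deterministic facts. First, the velocity of each gas particle changes monotonically, which limits its total later influence. Second, the tracer can postpone the incoming flux of gas but cannot reduce it. The separation of first collisions from recollisions, and the comparison with a Markov process by adding and deleting collisions, are ideas from Refs. [5,6].

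Sec. II defines the model and compares it with a Langevin equation. Sec. III obtains the equilibrium, and Sec. IV treats $1<\alpha<2$. Sec. V derives the fractional Fokker–Planck equation. Technical facts are proved in Appendix A.

## II. Model and Time Dependent Solution

The tracer has position $Q(t)$ and right-continuous velocity $V(t)$, with $Q(0)=0$ and $V(0)=V_0$. The initial positions and velocities of the gas form a Poisson process with intensity $f(v)\,dx\,dv$, where $f$ is an even probability density. Setting the number density to one only fixes the unit of time. Brackets denote averages over $f$, and $\mu_j=\langle|v|^j\rangle$.

Gas particles pass through each other and collide elastically with the tracer:

$$V'=V+\lambda(v-V),\qquad v'=V-(1-\lambda)(v-V),\qquad \lambda=\frac{2\epsilon}{1+\epsilon}. \tag{2}$$

We take $\epsilon\le1/3$, so that $\lambda\le1/2$, and write $w=|v-V|$. In collision formulas $V$ is the velocity just before the collision. The dynamics exists almost surely if $\mu_1<\infty$ (Appendix A). In this section we assume finite pressure, $\mu_2<\infty$, and $C$ denotes absolute constants.

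### A. First collisions

Set $\chi(t,v)=1$ if the straight line of slope $v$ through $(t,Q(t))$ avoids the tracer's path at all earlier times, and $\chi(t,v)=0$ otherwise. Given the past, first collisions occur with intensity

$$\chi(t,v)\,w\,f(v)\,dt\,dv. \tag{3}$$

This formula is exact (Appendix A).

The integral $\int_0^t\chi w\,ds$ is the length of the interval $\{Q(s)-vs:0\le s\le t\}$. It is therefore at least $|Q(t)-vt|$. Adding the two velocities $v=\pm u$, with $u>0$, gives the flux inequality

$$\int_0^t\sum_{v=\pm u}\chi w\,ds\ \ge\ 2ut. \tag{4}$$

Call a process $N$ *negligible* if $\limsup_{t\to\infty}N(t)/t\le0$ almost surely and $\mathbb EN(\tau)\le0$ for every bounded stopping time $\tau$. We write $X\preceq Y$ if $X\le Y+N$ for some negligible $N$. Appendix A proves two facts.

**(N1)** Consider a sum over collisions whose terms are predictable and bounded by $K(1+|v|)$, and whose intensity is bounded by $K(1+|v|)f(v)$, for a constant $K$. The sum minus its compensator, that is, its integrated conditional mean rate, is negligible.

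**(N2)** Let $I(t)$ be the sum of $|v|$ over all first collisions up to time $t$. Then $\mu_2t\preceq I(t)$.

### B. Recollisions

Fix a velocity scale $\theta>0$. Define the convex function $\Phi_\theta$ by $\Phi_\theta(0)=0$ and

$$\Phi_\theta'(x)=\phi(x)=\max\{-1,\min(x/\theta,1)\}.$$

We write $\Phi=\Phi_\theta$. It satisfies

$$0\le\Phi(x+h)-\Phi(x)-\phi(x)h\le\min\{h^2/(2\theta),\,2|h|\}. \tag{5}$$

Errors will be measured by

$$e(u)=\theta^2\,\mathbf 1_{u\le5\theta}+u^2\min(\lambda u/\theta,1),\qquad \langle e\rangle=\langle e(|v|)\rangle .$$

Call a first collision *ordinary* if $|V|\le5\max(|v|,\theta)$, and *fast* otherwise. Ordinary collisions have intensity $\sigma wf$, where $\sigma=\chi\mathbf 1_{|V|\le5\max(|v|,\theta)}$. They satisfy $w\le6\max(|v|,\theta)$. Let $R(t)$ be the sum of $|V'-V|$ over all recollisions and fast collisions up to time $t$.

A speed $u>5\theta$ is *intact* at time $t$ if $|V|<u$ and $\chi(t,u)=\chi(t,-u)=1$. Otherwise it is *broken*. Put

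$$d(t,u)=\begin{cases}0,&u\le5\theta,\\ uV\phi(V),&u\text{ intact},\\ u^2,&u\text{ broken},\end{cases}\qquad D(t)=\int_0^\infty d(t,u)f(u)\,du .$$

We shall prove

$$\tfrac12R(t)+\lambda\int_0^tD(s)\,ds\ \preceq\ \Phi(V_0)+C\lambda\langle e\rangle t. \tag{6}$$

This controls both the recollisions and the first collisions that are missing because of a cavity.

*Step 1: all recollisions of one particle.* Take a particle to the right of the tracer. At each of its collisions $v<V$, and Eq. (2) gives $v'\ge V+w/2$. Hence the intervals $[v,V]$ of its successive recollisions are disjoint. They all lie above the velocity $v^{(1)}$ with which it left its first collision.

Since $V'=(1-\lambda)V+\lambda v$, convexity gives

$$\Phi(V')-\Phi(V)+\tfrac12|V'-V|\le\lambda\int_v^V\left[\tfrac12-\phi(y)\right]dy\le\tfrac32\lambda\,\big|[v,V]\cap(-\infty,\theta]\big| .$$

The sum over all recollisions of this particle is therefore at most $\frac32\lambda(\theta-v^{(1)})_+$. The left side of the tracer is symmetric. On either side the sum is at most $\frac32\lambda q$, where

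$$q=\big(\theta+V\,\mathrm{sgn}(v-V)-w/2\big)_+$$

is evaluated at the particle's first collision.

*Step 2: fast collisions.* By symmetry let $V>5\max(|v|,\theta)$. Then $q=0$, $w\ge4|v|$ and $V'\ge2V/5>\theta$. Thus $\Phi(V')-\Phi(V)=-\lambda w$, and

$$\Phi(V')-\Phi(V)+\tfrac12|V'-V|+2\lambda|v|\le0 .$$

*Step 3: summation.* The first two steps give

$$\Phi(V(t))+\tfrac12R(t)+2\lambda I(t)\le\Phi(V_0)+\sum_{\rm ordinary}\left[\Phi(V')-\Phi(V)+\tfrac32\lambda q+2\lambda|v|\right].$$

Apply (N1) to the sum and (N2) to $I$, noting that $2\mu_2=\int_0^\infty4u^2f(u)\,du$. The Taylor remainder in Eq. (5), multiplied by $\sigma w$, is at most $C\lambda e(|v|)$. Therefore

$$\tfrac12R(t)\preceq\Phi(V_0)+C\lambda\langle e\rangle t+\lambda\int_0^t\!ds\int_0^\infty G(s,u)f(u)\,du, \tag{7}$$

where

$$G=\sum_{v=\pm u}\sigma w\left[\phi(V)(v-V)+\tfrac32q+2u\right]-4u^2 .$$

*Step 4: a pointwise bound on $G$.* If $u\le5\theta$, then $G\le C\theta^2\le Ce(u)$. For $u>5\theta$ we claim that $G\le-d$. By symmetry take $V\ge0$, and abbreviate $\phi=\phi(V)$.

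If $V\ge u$, then $\phi=1$ and $q=0$. Each of the two terms in the sum is $\sigma w(2u-w)\le u^2$, so $G\le-2u^2$.

If $V<u$, then $\sigma=\chi$. For $v=-u$ we have $q=0$. For $v=u$ we have $q=0$ when $V\le\theta$, and $q\le2V$ when $V>\theta$; in both cases $q\le2V\phi$. The two terms, when present, are thus bounded by

$$G_+=(u-V)\,[\phi\,(u-V)+3V\phi+2u],\qquad G_-=(u+V)\,[2u-\phi\,(u+V)] .$$

For an intact speed both are present, and

$$G\le-4uV\phi+3V\phi\,(u-V)\le-uV\phi .$$

For a broken speed at most one is present. We have $G_+\le(u-V)(3u+2V)\le3u^2$. Also $G_-\le12u^2/5$ if $V\le\theta$, and $G_-\le u^2$ if $V>\theta$. Hence $G\le-u^2$.

This proves the claim, and Eq. (6) follows from Eq. (7).

### C. Comparison with a Langevin equation

Let $(t_j,v_j)$ be a Poisson process with intensity $|v|f(v)\,dt\,dv$. Let $U$ solve

$$\dot U=-\gamma U+\lambda\sum_jv_j\,\delta(t-t_j),\qquad \gamma=2\lambda\mu_1,\qquad U(0)=V_0. \tag{8}$$

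Define

$$\Delta(\theta)=\theta\sqrt\lambda+\langle e\rangle/\mu_1 .$$

**Theorem 1.** *Let $f$ be even with $\mu_2<\infty$, and let $\epsilon\le1/3$ and $\theta>0$. The processes $V$ and $U$ can be constructed on one probability space so that, almost surely,*

$$\limsup_{t\to\infty}\frac1t\int_0^t\min\{|V(s)-U(s)|,\theta\}\,ds\le C\Delta(\theta). \tag{9}$$

*Moreover, for every $t$ and every stopping time $\tau\le t$,*

$$\mathbb E|V(\tau)-U(\tau)|\le C\left[(1+\gamma t)\Delta(\theta)+V_0^2/\theta\right]. \tag{10}$$

*The constant $C$ is absolute.*

*Proof.* Retain each ordinary collision with probability $\min(1,|v|/w)$. Add further points with intensity $(|v|-\sigma w)_+f$, by thinning an independent Poisson process. The resulting point process has the deterministic intensity $|v|f$, so it is Poisson (Ref. [10], Theorem II.4.8). We use it to drive $U$.

Put $Z=V-U$. Between jumps $\dot Z=\gamma U$. Apart from the jumps counted in $R$, there are three kinds:

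| Kind | Intensity divided by $f(v)$ | Jump of $Z$ |
|---|---|---|
| common | $\min(\sigma w,\lvert v\rvert)$ | $-\lambda V$ |
| tracer only | $(\sigma w-\lvert v\rvert)_+$ | $\lambda(v-V)$ |
| Langevin only | $(\lvert v\rvert-\sigma w)_+$ | $-\lambda v$ |

Let $\eta=\theta\sqrt\lambda$, $\Psi=\Phi_\eta$, $\psi=\Psi'$ and $c(x)=\theta\phi(x)$. Write $\lambda J(t,u)f(u)\,du$ for the mean rate of change of $\Psi(Z)$ due to these three kinds of jumps with $v=\pm u$. We claim that

$$J\le-4u\,c(V)\psi(Z)+C(d+e). \tag{11}$$

If $u\le5\theta$, both $|J|$ and $4u|c(V)|$ are at most $C\theta^2\le Ce$. If $u>5\theta$ and either $u$ is broken or $\lambda u>\theta$, both are at most $Cu^2\le C(d+e)$.

There remains an intact speed with $\lambda u\le\theta$. Take $V\ge0$. The jumps are $-\lambda V$, $-\lambda u$ and $-\lambda(u+V)$, with rates $2u-V$, $V$ and $V$. They have the same sign, their sizes are at most $2\lambda u$, and their total mean rate is $-4\lambda uV$.

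For $V>\theta$, both $|J|$ and $4u\,c(V)$ are at most $4uV=4d$. For $V\le\theta$, Eq. (5) with $\eta$ in place of $\theta$ gives

$$J+4uV\psi(Z)\le\frac{4\lambda u^2V}{\eta}=\frac{4\sqrt\lambda\,u^2V}{\theta}\le\frac{2uV^2}{\theta}+\frac{2\lambda u^3}{\theta}=2d+2e .$$

This proves Eq. (11).

Now integrate Eq. (11), using $\lambda\int_0^\infty4uf\,du=\gamma$. Add the drift $\gamma U\psi(Z)$ and the jumps counted in $R$. By (N1) and Eq. (6),

$$\Psi(Z(t))+\gamma\int_0^t\psi(Z)[c(V)-c(U)]\,ds\preceq C\Phi(V_0)+C\lambda\langle e\rangle t+\gamma\int_0^t|U-c(U)|\,ds. \tag{12}$$

The following inequalities are immediate from the definitions:

$$\psi(Z)[c(V)-c(U)]\ge|c(V)-c(U)|-\eta,$$

$$\tfrac12\min(|Z|,\theta)\le|c(V)-c(U)|+(|U|-\theta/2)_+,$$

$$|U-c(U)|\le(|U|-\theta/2)_+\le U\phi(U).$$

Next apply Eq. (5) and (N1) to $\Phi(U)$. The linear jump term vanishes because $f$ is even, so

$$\gamma\int_0^tU\phi(U)\,ds\preceq\Phi(V_0)+2\lambda\langle e\rangle t .$$

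Inserting these bounds in Eq. (12) yields

$$\Psi(Z(t))+\frac\gamma2\int_0^t\min(|Z|,\theta)\,ds\preceq C\Phi(V_0)+C\gamma\Delta t. \tag{13}$$

Dividing by $\gamma t$ gives Eq. (9). Taking expectations at $\tau$ gives Eq. (10), since $\Psi(Z)\ge|Z|-\eta/2$ and $\Phi(V_0)\le V_0^2/(2\theta)$. ∎

## III. Equilibrium

The solution of Eq. (8) approaches the stationary process $\lambda\sum_{t_j\le t}v_je^{-\gamma(t-t_j)}$ exponentially fast, where the Poisson process is extended to negative times. This process is ergodic, being a stationary function of a Poisson process. Its distribution $W_0$ has the characteristic function

$$\bar W_0(k)=\exp\left[-\frac1\gamma\int_0^{\lambda|k|}\Lambda(y)\frac{dy}{y}\right],\qquad \Lambda(k)=\langle|v|(1-\cos kv)\rangle. \tag{14}$$

For a velocity scale $a$, let $\pi_t$ be the distribution of $V(s)/a$ when $s$ is uniform on $[0,t]$ and the initial gas configuration is fixed. Let $W_0^{(a)}$ be $W_0$ in the same units. We measure distances by

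$$\mathrm{dist}(P,P')=\sup\left\{\left|\int g\,dP-\int g\,dP'\right|:\ |g|\le1,\ \mathrm{Lip}(g)\le1\right\},$$

which metrizes weak convergence. If $\theta\ge a$, then $|g(V/a)-g(U/a)|\le2\min(|Z|,\theta)/a$. Theorem 1 and ergodicity therefore give

$$\limsup_{t\to\infty}\mathrm{dist}\big(\pi_t,W_0^{(a)}\big)\le C\Delta(\theta)/a\quad\text{almost surely}. \tag{15}$$

Because collisions sample the flux $|v|f(v)$, the relevant truncated variance is

$$S(x)=\langle|v|^3\mathbf 1_{|v|\le x}\rangle .$$

Suppose that $S$ is regularly varying with index $2-\beta$, where $1<\beta\le2$. This is the classical condition for the normalized flux distribution to be attracted to a stable law of index $\beta$. It implies (Ref. [11], Secs. VIII.9 and XVII.5)

$$\Lambda(k)\sim c_\beta k^2S(1/|k|)\quad(k\to0),\qquad \langle v^2\mathbf 1_{|v|>x}\rangle=O\big(S(x)/x\big), \tag{16}$$

with $c_\beta=\Gamma(3-\beta)|\cos(\pi\beta/2)|/[\beta(\beta-1)]$. In particular $\mu_2<\infty$. Choose $x_\epsilon\to\infty$ and $a$ so that

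$$c_\beta S(x_\epsilon)/x_\epsilon^2\sim\beta\gamma,\qquad a=\lambda x_\epsilon. \tag{17}$$

Let $l_\beta$ be the stable law with characteristic function $e^{-|k|^\beta}$.

**Theorem 2.** *Let $f$ be even and let $S$ be regularly varying with index $2-\beta\in[0,1)$. There is a deterministic $\delta(\epsilon)$, tending to zero with $\epsilon$, such that for every $V_0$ and almost every initial gas configuration*

$$\limsup_{t\to\infty}\mathrm{dist}(\pi_t,l_\beta)\le\delta(\epsilon).$$

*Proof.* By Eq. (16) and Karamata's theorem,

$$-\ln\bar W_0(k/a)\sim\frac{\Lambda(k/x_\epsilon)}{\beta\gamma}\longrightarrow|k|^\beta .$$

Thus $W_0^{(a)}\to l_\beta$.

Eq. (17) shows that $a$ is asymptotically proportional to $S(x_\epsilon)/x_\epsilon$, so $a\to0$. Take $\theta=Ka$ with $K\ge1$ fixed. The terms $\theta\sqrt\lambda$ and $\theta^2$ in $\Delta$ are $o(a)$. By Eq. (16), the remaining term satisfies

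$$\left\langle v^2\min\left(\frac{|v|}{Kx_\epsilon},1\right)\right\rangle\le C_f\frac{S(Kx_\epsilon)}{Kx_\epsilon}\sim C_fK^{1-\beta}\frac{S(x_\epsilon)}{x_\epsilon},$$

where $C_f$ depends only on $f$. Hence $\limsup_{\epsilon\to0}\Delta(Ka)/a\le C_f'K^{1-\beta}$. Since $\beta>1$, we can let $K=K(\epsilon)$ grow slowly enough that

$$K\to\infty,\qquad\Delta(Ka)/a\to0. \tag{18}$$

Eq. (15) completes the proof. ∎

### A. Gauss–Maxwell–Boltzmann Equilibrium

If $\mu_3<\infty$, then $\beta=2$ and the equilibrium is Maxwellian, with variance $2a^2\sim T_2/M$ and

$$T_2=\frac{m\mu_3}{2\mu_1}.$$

For a Maxwellian gas this is the gas temperature. In general it differs from the constant-rate value $m\mu_2$.

At $\alpha=3$ in Eq. (1) we have $S(x)\sim3A\ln x$. The equilibrium is still Maxwellian, now with variance $3A\epsilon\ln(1/\epsilon)/(4\mu_1)$ to leading order.

### B. Lévy Equilibrium

For $2<\alpha<3$ we have $S(x)\sim A\alpha x^{3-\alpha}/(3-\alpha)$, so $\beta=\alpha-1$. Eq. (17) becomes

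$$a^\beta\sim\frac{2^{\beta-1}T_\beta}{\beta\,\Gamma(1+\beta)M^{\beta-1}},\qquad T_\beta=\frac{\pi\alpha A\,m^{\beta-1}}{4\mu_1\sin(\pi\beta/2)}. \tag{19}$$

The limiting characteristic function $\exp(-a^\beta|k|^\beta)$ has the form found by the thermodynamic approach of Ref. [1]. Its index is lowered by one, and $T_\beta$ is the generalized temperature. Every index between 1 and 2 therefore arises from a gas of finite energy density.

Changing the velocity scale of the gas merely rescales the motion, so both approaches of Ref. [1] carry over. In the thermodynamic approach that scale is proportional to $m^{-(\beta-1)/\beta}$, and the equilibrium is asymptotically independent of $m$. In the scaling approach it is $\sqrt{T/m}$, and $a\propto\sqrt{T/M}\,\epsilon^{1/2-1/\beta}$.

**Remark 1.** The error can be made explicit. If $f$ is bounded and $2<\alpha<3$, then

$$\Delta=O\big(\theta\sqrt\lambda+\theta^3+(\lambda/\theta)^{\alpha-2}\big).$$

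With $\theta=\lambda^{(\alpha-2)/(\alpha+1)}$, the right side of Eq. (15) is $O\big(\epsilon^{2(\alpha-2)^2/(\alpha^2-1)}\big)$. We do not claim that this exponent is optimal.

**Remark 2.** Taking expectations in Eq. (13) and using Markov's inequality gives a statement about individual times. For any $\delta>0$, consider the times $t$ at which the law of $V(t)/a$ is farther than $\delta$ from $l_\beta$. The upper density of this set tends to zero with $\epsilon$. We do not prove that the law of $V(t)$ converges at fixed $\epsilon$.

## IV. Gases with Infinite Pressure

For $1<\alpha<2$ and fixed $f$, the equilibrium of Ref. [1] has width $\epsilon^{1-1/\alpha}$ and concentrates at zero. The Newtonian tracer behaves differently.

**Theorem 3.** *Let $f$ be even and satisfy Eq. (1) with $1<\alpha<2$. There is $c>0$, depending only on $f$, such that for all sufficiently small $\epsilon$ and every $V_0$,*

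$$\liminf_{t\to\infty}\frac1t\int_0^t\mathrm{Prob}\left(|V(s)|>c\,\epsilon^{-(2-\alpha)/\alpha}\right)ds\ge c .$$

*Proof.* Here constants may depend on $f$. Put $\beta=\alpha-1\in(0,1)$. Fix $K\ge1$, and set

$$L=6K/\lambda,\qquad\kappa=K^2L^{\beta-1}=6^{\beta-1}K^\alpha\lambda^{2-\alpha}.$$

Eq. (1) gives, for all $y>0$,

$$\langle|v|^\alpha\mathbf 1_{y\le|v|\le5y}\rangle\le C,\qquad\langle v^2\mathbf 1_{|v|\le y}\rangle\le Cy^{1-\beta}. \tag{20}$$

Let $g(V)$ equal 1 for $|V|\le K$ and 0 for $|V|\ge2K$, with linear interpolation. A slow tracer may be shielded from the gas by its earlier motion. To account for this, define

$$H_\pm(t)=\sup_{s<t}\frac{\pm[Q(t)-Q(s)]}{t-s},\qquad Y=\max\{L,\min(H_+,H_-)\},$$

with $Y(0)=L$. The function $Y$ has three properties.

- For at least one sign of $v$, $\chi(t,v)=1$ whenever $|v|>Y$.
- $Y$ cannot increase while $|V|\le2K$.
- At any collision of a particle with initial velocity $v$, we have $Y\le\max(L,|v|)$.

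The first two follow from the definition. For the third, a particle on the right has always stayed on the right and has always had velocity at least $v$. Hence $Q(t)-Q(s)\ge v(t-s)$, and $H_-\le|v|$. The other side is symmetric.

The nonnegative quantity $g(V)Y^\beta$ thus does not increase between collisions. At a collision it changes by $Y^\beta[g(V')-g(V)]$. Its total loss at collisions is at most $L^\beta$ plus its total gain. We estimate both using Eq. (3).

*Losses.* When $|V|\le K$, first collisions with $|v|>Y$ occur at a rate of at least

$$\tfrac14\langle|v|\mathbf 1_{|v|>Y}\rangle\ge c_1Y^{-\beta}.$$

Each leads to $|V'|\ge5K$. The mean loss rate is therefore at least $c_1\mathbf 1_{|V|\le K}$.

*Gains at first collisions.* A gain requires $|V|>K$ and $|V'|<2K$.

If $|v|\le L$, this forces $|V|\le16K$, and the gain is at most $L^\beta\lambda w/K$. By Eq. (20) the mean rate is at most $C(1+\kappa)$.

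If $|v|>L$, it forces $w\le3|v|$ and $y\le|v|\le2y$, where $y=3(1-\lambda)|V|/(4\lambda)$. The gain is at most $|v|^\beta$, so the mean rate is at most $C$.

*Gains at recollisions.* Consider a particle on the right. Apply the argument of Step 1 in Sec. II B to the convex function $(2K-V)_+/K$. The total increase of $g$ at this particle's recollisions is at most $\lambda(2K-v^{(1)})_+/K$.

The total is also at most 2. Indeed, the first increase is at most 1 and leaves the particle with velocity above $K$. By the same argument, all later increases sum to at most $\lambda$.

We may thus charge to its first collision the amount

$$\max(L,|v|)^\beta\min\left\{2,\ \frac\lambda K\,(2K-V-w/2)_+\right\}.$$

This vanishes for $V>2K$. For $|V|\le2K$ it requires $w\le8K$ and $|v|\le10K\le L$, and its mean rate is at most $C\kappa$. For $V<-2K$ it requires $|V|\le|v|\le5|V|$, with $w\le|v|$. The charge is then at most

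$$C\max(L,|v|)^\beta\min(1,|v|/L)\le C|v|^\beta,$$

and its mean rate is at most $C$ by Eq. (20). Particles on the left are treated in the same way.

Let $p(t)=t^{-1}\int_0^t\mathrm{Prob}(|V(s)|>K)\,ds$. Comparing the expected losses and gains gives

$$c_1(1-p)\le L^\beta/t+C(1+\kappa)p+C\kappa .$$

Take $K=c\,\epsilon^{-(2-\alpha)/\alpha}$, with $c$ so small that $\kappa\le1$ and $C\kappa\le c_1/2$. For small $\epsilon$ we have $K\ge1$, and

$$\liminf_{t\to\infty} p(t)\ge \frac{c_1}{2(c_1+2C)}.$$

Decreasing $c$ if necessary proves the theorem. ∎

## V. Back to Dynamics: Fractional Fokker–Planck Equation

Return to the assumptions of Theorem 2, and let $V_0=aX_0$ with $X_0$ fixed. Choose $\theta=Ka$ as in Eq. (18). Apply Eq. (10) at the first time at which $|V-U|>\delta a$, stopped at $t/\gamma$. This gives

$$\mathrm{Prob}\left(\sup_{s\le t/\gamma}|V(s)-U(s)|>\delta a\right)\le\frac C\delta\left[(1+t)\frac{\Delta(Ka)}a+\frac{X_0^2}K\right]\longrightarrow0 .$$

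Measure velocity in units of $a$ and time in units of $1/\gamma$. The noise in Eq. (8) is then a Lévy process with exponent $\Lambda(k/x_\epsilon)/\gamma\to\beta|k|^\beta$. It converges in the Skorokhod topology to the stable process $\mathcal L$ with this exponent (Ref. [10], Corollary VII.3.6).

The solution of a linear Langevin equation depends continuously on its noise. Hence $V(t/\gamma)/a$ converges in that topology to the solution of

$$dX=-X\,dt+d\mathcal L,\qquad X(0)=X_0 .$$

In physical units, the distribution of the limiting process obeys

$$\frac{\partial W}{\partial t}=D_\beta\frac{\partial^\beta W}{\partial|V|^\beta}+\gamma\frac{\partial(VW)}{\partial V},\qquad D_\beta=\beta\gamma a^\beta ,$$

where the Riesz derivative has Fourier symbol $-|k|^\beta$. For $2<\alpha<3$, Eq. (19) gives the generalized Einstein relation

$$D_\beta\sim\frac{2^{\beta-1}T_\beta\,\gamma}{\Gamma(1+\beta)M^{\beta-1}} .$$

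This is the relation of Ref. [1], with all its coefficients now determined by the mechanics. The friction $\gamma\sim4\epsilon\mu_1$ is twice that of a constant-rate model with the same collision frequency $\mu_1$. The extra half arises because a moving tracer is struck more often from the front.

## VI. Summary

Lévy equilibrium requires neither molecular chaos nor a uniform collision rate. It is the Rayleigh limit of the long-time velocity statistics of a Newtonian tracer, for almost every initial configuration of a suitable gas. The controlling distribution is the flux $|v|f(v)$. This lowers the stable index by one and moves the boundary of Maxwellian behavior from $\alpha=2$ to $\alpha=3$. For $1<\alpha<2$ the narrow equilibrium of the constant-rate model does not occur.

Three questions remain open: the borderline $\alpha=2$, the form of the equilibrium for $1<\alpha<2$, and the existence of a limiting distribution at fixed $\epsilon$.

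## Appendix A

*Existence of the dynamics.* Finitely many elastic point masses on a line undergo only finitely many collisions, provided no multiple collision occurs [12]. The initial data leading to a multiple collision have Lebesgue measure zero. By Galilean invariance this remains true with the tracer's initial state fixed.

Fix $t$, and let $B_L$ be the set of particles whose free trajectories meet $[-L,L]$ by time $t$. This set is finite, with mean size $2L+\mu_1t$. A particle of $B_L$ with $|v|>\delta L$ has $|x|\le(t+1/\delta)|v|$. Since $\mu_1<\infty$, only finitely many particles of the whole gas satisfy this last inequality. The largest initial speed $v_L$ in $B_L$ is therefore $o(L)$ almost surely.

Run the dynamics with $B_L$ alone. The tracer's velocity increases only in a collision with a particle on its left, and only to a value below that particle's initial velocity. The analogous statement holds on the right. Hence $|V|\le\max(|V_0|,v_L)$. For large $L$ the tracer stays in $(-L,L)$ until time $t$ and meets no other particle. This defines the infinite dynamics.

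*Intensity of first collisions.* Let $\tau(x,v)$ be the first time at which the line $x+vs$ meets the tracer's path. Adding a particle at $(x,v)$ does not change the motion before $\tau(x,v)$. For nonnegative predictable $h$, the Mecke formula (Ref. [13], Theorem 4.1) therefore gives

$$\mathbb E\sum_{\text{first collisions}}h(t_i,v_i)=\mathbb E\int f(v)\,dv\int h(\tau(x,v),v)\,dx ,$$

with $h(\infty,v)=0$. The set $\{x:\tau(x,v)\le t\}$ is the interval $\{Q(s)-vs:s\le t\}$. Its length grows at the rate $\chi w$, which proves Eq. (3). The independent randomness used to construct $U$ does not affect this argument.

*Proof of (N1).* The compensated sum is a martingale, because $\mu_2<\infty$. Split it according to whether $|v|\le s$ or $|v|>s$ at the collision time $s$.

The first part has a predictable quadratic variation whose integral against $(1+s)^{-2}$ is at most

$$K^3\int_0^\infty\frac{\langle(1+|v|)^3\mathbf 1_{|v|\le s}\rangle}{(1+s)^2}\,ds=K^3\langle(1+|v|)^2\rangle<\infty .$$

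By martingale convergence and Kronecker's lemma, this part is $o(t)$ almost surely.

The expected total number of collisions in the second part is at most $K\langle|v|(1+|v|)\rangle<\infty$. The rate of its compensator is at most $K^2\langle(1+|v|)^2\mathbf 1_{|v|>s}\rangle$, which tends to zero. This part is also $o(t)$.

*Proof of (N2).* Restrict $I$ to $|v|\le L$, and call the result $I_L$. By Eq. (4), its compensator satisfies

$$\hat I_L(t)\ge t\,\langle v^2\mathbf 1_{|v|\le L}\rangle .$$

Optional stopping and $L\to\infty$ give $\mathbb EI(\tau)\ge\mu_2\mathbb E\tau$.

The martingale $I_L-\hat I_L$ has predictable quadratic variation at most $L\hat I_L$. For large $L$, the martingale strong law then gives $I_L/\hat I_L\to1$ almost surely. Letting $L\to\infty$ yields $\liminf_{t\to\infty}I(t)/t\ge\mu_2$.
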